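\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{On almost K\"ahler manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every sufficiently large even dimension, closed simply connected almost K\"ahler manifolds of positive Ricci curvature that are not homotopy equivalent to any compact K\"ahler manifold. The Ricci tensor lies between $g$ and $40g$, and the covariant derivative of the almost complex structure can be made arbitrarily small in operator norm. The examples come from a symplectic reduction attached to an arbitrary symplectic hypersurface of projective space, whose Ricci curvature is, to leading order, a Hessian of the moment map.
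\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology of closed symplectic manifolds that carry a compatible metric of positive Ricci curvature. By an almost K\"ahler manifold $(W,\omega,J,g)$ we mean a symplectic manifold with an almost complex structure $J$ such that $g=\omega(\cdot,J\cdot)$ is a Riemannian metric. Since the examples of Thurston \cite{Th} and McDuff \cite{McD} it has been known that such a manifold need not have the topology of a K\"ahler manifold. The question we address is whether this can still happen when
\begin{equation}\label{pos}
\Ric_g>0.
\end{equation}

Earlier results on non-negative Ricci curvature all point towards rigidity. Sekigawa \cite{Se} proved that a closed almost K\"ahler Einstein manifold of non-negative scalar curvature is K\"ahler, which is the non-negative case of the Goldberg conjecture \cite{Go}. The same conclusion holds if the Ricci tensor is $J$-invariant and $\lambda g\leq \Ric\leq 2\lambda g$ for some $\lambda\geq0$ (Dr\u aghici \cite{Dr}), or if $\Ric\geq 0$ and the covariant derivatives of the Ricci tensor commute with $J$ (Kirchberg \cite{Kirch}); see \cite{AD} for a survey. Recently Nguyen, Ning and Pusey-Nazzaro \cite{NNP} showed that $\Ric\geq 0$ alone forces integrability when $W$ is symplectically aspherical, or is a four-manifold not diffeomorphic to a rational surface. In particular, in dimension four, \eqref{pos} implies that $W$ is diffeomorphic to a K\"ahler manifold. One can of course perturb the complex structure of a Fano manifold without losing \eqref{pos}, but this gives no new topology. The twistor spaces of hyperbolic manifolds studied by Reznikov \cite{Re} and Fine--Panov \cite{FP} include non-K\"ahler symplectic manifolds with positive first Chern class, but their fundamental groups are infinite, and so they carry no metric satisfying \eqref{pos}. To our knowledge, no closed almost K\"ahler manifold satisfying \eqref{pos} was known that does not admit a K\"ahler structure.

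Our main result is that such manifolds exist, even with a bound on the Ricci pinching that is independent of the dimension.

\begin{thm}\label{thm:main}
For every $\vep>0$ and every sufficiently large integer $m$, there is a closed simply connected almost K\"ahler manifold $(W,\omega,J,g)$ of real dimension $2m$ such that
\begin{equation*}
g\leq \Ric_g\leq 40g,\qquad |(\nabla_uJ)v|\leq \vep|u||v|\quad\text{for all tangent vectors } u,v,
\end{equation*}
and $b_k(W)=1$ for some odd $k$. In particular, $W$ is not homotopy equivalent to a compact K\"ahler manifold.
\end{thm}

We deduce this from a general construction. A \emph{symplectic hypersurface of degree $d$} in $\CC\PP^n$ is a closed symplectic submanifold of real codimension two which is Poincar\'e dual to $d$ times the hyperplane class $H$. No further assumption is made on it.

\begin{thm}\label{thm:host}
Let $Y\subset\CC\PP^n$ be a symplectic hypersurface of degree $d$, where $n,d\geq2$, and let $\vep>0$. For every sufficiently large $r$ there is a closed simply connected almost K\"ahler manifold $W_r$ of real dimension $2(n+2r-1)$ such that
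\begin{equation*}
g\leq \Ric_g\leq \frac{d(d+2)}{2}\,g,\qquad |(\nabla_uJ)v|\leq \vep|u||v|,
\end{equation*}
and $b_k(W_r)=b_{k-2r}(Y)$ for all odd $k$.
\end{thm}

When $Y$ is a complex hypersurface, $W_r$ is the manifold given by the Cayley trick, which Kiem, Kim, Lee and Lee \cite{KKLL} used to embed the derived categories of complete intersections in those of Fano manifolds. In that case a metric of positive Ricci curvature is supplied by Yau's theorem \cite{Yau}. That theorem is not available for a general $Y$, and we write the metric down instead. Its Ricci tensor turns out to be an affine function of $r$. The coefficient of $r$ is a Hessian of the moment map, up to an error that involves no derivatives of the Cauchy--Riemann defect of an equation for $Y$. The idea that high-dimensional fibres convert the positivity of a Hessian into positive Ricci curvature is familiar from warped products and the Bakry--\'Emery tensor (cf.\ \cite{Lott}). To obtain Theorem \ref{thm:main} we apply Theorem \ref{thm:host} to a symplectic octic in $\CC\PP^3$ with $b_1=1$, which we build from Auroux's disconnected hyperplane sections of the four-torus \cite{Gi}.

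\begin{rem}
The bound on $\nabla J$ is a bound on the operator norm, and we make no claim about the Hilbert--Schmidt norm. We also do not estimate how large $m$ has to be.
\end{rem}

We do not know whether the constant $40$ can be replaced by one arbitrarily close to $1$, or whether there are examples in dimension six. The paper is arranged as follows. In section \ref{sec:red} we construct $W_r$ and compute its Betti numbers. Section \ref{sec:ric} contains the curvature computation and the proof of Theorem \ref{thm:host}. In section \ref{sec:octic} we construct the octic and prove Theorem \ref{thm:main}. The appendix provides the nearly holomorphic equation for $Y$ on which section \ref{sec:red} is based.

\section{A symplectic reduction attached to a hypersurface}\label{sec:red}

In this section and the next we fix $Y$, $n$ and $d$ as in Theorem \ref{thm:host}. The construction depends on two small numbers $\delta$ and $\kappa$ and on the integer $r$, which are chosen in this order. The letter $C$ stands for constants depending only on $d$. We write $\omega_0$ for the standard symplectic form on any $\CC^k$, and $\omega_{FS}$ for its reduction at the unit sphere. For a complex one-form $\gamma$ we denote by $|\gamma|^2$ the quadratic form $v\mapsto|\gamma(v)|^2$. If $\gamma$ has type $(1,0)$ or $(0,1)$, then $\|\gamma\|$ is its operator norm, so that $\|dz\|=1$ on $\CC$. For a symmetric tensor $h$, the inequality $|h|\leq cg$ means that $|h(v,v)|\leq c\,g(v,v)$ for all $v$.

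An $\omega_{FS}$-compatible almost complex structure $J$ on $\CC\PP^n$ determines an $\omega_0$-compatible structure $\hat J$ on $\CC^{n+1}\setminus\{0\}$. At the point $x$ it is multiplication by $i$ on $\CC x$, and the lift of $J$ on $(\CC x)^\perp$. It is $\CC^*$-invariant, and the associated metric is homogeneous of degree two. We regard sections of $\sO(d)$ as functions on $\CC^{n+1}\setminus\{0\}$ with $s(\lambda x)=\lambda^ds(x)$. The differential of such a function is complex linear on $\CC x$, and on the unit sphere its restriction to $(\CC x)^\perp$ is the covariant derivative. By Proposition \ref{inflate} in the appendix, we can choose $J$ and a section $s$, vanishing transversely along a submanifold diffeomorphic to $Y$, such that with respect to $\hat J$,
\begin{equation}\label{dbars}
\|\dbar s\|\leq \delta\,\frac{|s|}{|x|}.
\end{equation}

Both $\hat J$ and $s$ have to be modified near the origin. Let $J_\tau$, $\tau\in[0,1]$, be a smooth path of compatible structures from the standard one to $J$. Let $\tau(\cdot)$ be a smooth function with values in $[0,1]$ which vanishes near $0$ and equals $1$ on $[1/4,\infty)$. Put $J_V=\hat J_{\tau(|x|)}$ at the point $x$. This is a smooth, $S^1$-invariant, $\omega_0$-compatible structure on $V=\CC^{n+1}$. If $g_V$ is its metric and $E$ is the real Euler vector field, then
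\begin{equation}\label{cap}
g_V(E,\cdot)=\tfrac12\,d|x|^2,\qquad |\sL_Eg_V-2g_V|\leq\delta g_V.
\end{equation}
The second property holds provided $|x|\tau'(|x|)$ is uniformly small, and we arrange this by letting $\tau$ vary over a long logarithmic interval. Next, fix a smooth function $\phi$ which vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$, and set
$$\sigma(x)=\kappa\,\phi(|x|)\,s(x).$$

Let $\sA_r=V\times\CC\times\CC^r\times\CC^r$, with points $u=(x,y,z,w)$. We give it the form $\omega_0$, the almost complex structure $J_V\oplus i$ and the corresponding metric $g_\sA$. The torus $\TT=S^1\times S^1$ acts on the four factors with weights
$$\chi_x=(1,0),\qquad \chi_y=(-d,1),\qquad \chi_z=(1,0),\qquad \chi_w=(-1,1).$$
Up to a constant factor, the moment map is $\mu=(\mu_1,\mu_2)$, where
$$\mu_1=|x|^2+|z|^2-d|y|^2-|w|^2,\qquad \mu_2=|y|^2+|w|^2.$$
The function
$$F=y\,\sigma(x)+\sum_{j=1}^r z_jw_j$$
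has weight $(0,1)$, and we define
$$M_r=\{F=0,\ \mu=(d-1,1)\},\qquad W_r=M_r/\TT.$$
On the compact set $\{\mu=(d-1,1)\}$ we have
\begin{equation}\label{level}
|x|^2+|z|^2=d-1+\theta,\qquad\text{where }\ \theta=1+(d-1)|y|^2\in[1,d].
\end{equation}
In particular $(x,z)\neq0$ and $(y,w)\neq 0$ there, and so $\TT$ acts freely on this set.

We write $\alpha=\partial F$ and $\beta=\dbar F=y\,\dbar\sigma$, and we put
$$N=\|\alpha\|^2=|y|^2\|\partial\sigma\|^2+|\sigma|^2+|z|^2+|w|^2,\qquad p=\langle\bar\beta,\alpha\rangle,\qquad t=\frac pN.$$
Thus $t\alpha$ is the orthogonal projection of the $(1,0)$-form $\bar\beta$ on $\CC\alpha$. Note that $\beta$ and $p$ involve only $x$ and $y$.

\begin{lem}\label{small}
If $\kappa$ is small enough, independently of $r$, then at every point of $M_r$,
$$N>0,\qquad \|\beta\|\leq\delta N,\qquad \|\beta\|^2\leq 2d\,\delta^2N.$$
\end{lem}

\begin{proof}
We claim that $\|\beta\|\leq\delta(|z|^2+|w|^2)$ on $M_r$. If $|x|\geq1/2$, then \eqref{dbars} and the equation $F=0$ give
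$$\|\beta\|\leq2\delta|y\sigma|=2\delta\Big|\sum z_jw_j\Big|\leq\delta(|z|^2+|w|^2).$$
If $|x|\leq1/2$, then $|z|^2\geq1$ by \eqref{level}, while $\|\beta\|\leq\delta$ for small $\kappa$. This proves the claim. The two inequalities follow, because $|z|^2+|w|^2$ is at most $N$ and also at most $2d$. Finally, $N$ could only vanish where $z=w=0$. At such a point of $M_r$ we have $|y|=1$, $|x|^2=2d-1$ and $s(x)=0$. Then $ds\neq0$ by transversality and $\dbar s=0$ by \eqref{dbars}, and so $\partial\sigma\neq0$.
\end{proof}

From now on we assume that $18d\,\delta^2<1$. Then $M_r$ lies in the open set $U_r=\{9\|\beta\|^2<N\}$. On $U_r$ we have $|t|<1/3$, and we define
\begin{equation}\label{hdef}
\hat g=g_\sA+h,\qquad h=-\frac1N\left(|\beta|^2+\frac{|\bar\beta+t\beta|^2}{1-|t|^2}\right).
\end{equation}
Since
\begin{equation}\label{hbound}
|h|\leq\frac{2}{1-|t|}\,\frac{\|\beta\|^2}{N}\,g_\sA\leq \frac{3\|\beta\|^2}{N}\,g_\sA,
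\end{equation}
the tensor $\hat g$ is a Riemannian metric on $U_r$. It is $\TT$-invariant. As $\|\beta\|<\|\alpha\|$, the differential $dF=\alpha+\beta$ is onto, and $Z_r=U_r\cap\{F=0\}$ is a submanifold.

\begin{lem}\label{compatible}
The restrictions of $\omega_0$ and $\hat g$ to $Z_r$ form an almost K\"ahler structure.
\end{lem}

\begin{proof}
At a point of $Z_r$, complete $e^1=\alpha/\sqrt N$ to a unitary basis $e^1,\dots,e^k$ of $(1,0)$-forms. The form $\psi=\bar\beta-t\alpha$ is a linear combination of $e^2,\dots,e^k$. On $TZ_r$ we have $\alpha=-\beta$, and hence
$$\psi=\bar\beta+t\beta=-(\bar\alpha+t\alpha),\qquad \psi\wedge\bar\psi=-(1-|t|^2)\,\alpha\wedge\bar\alpha.$$
Since $|t|<1$, a vector in $TZ_r$ that is killed by $\psi$ is also killed by $\alpha$. Therefore $(e^2,\dots,e^k)$ is an isomorphism $TZ_r\to\CC^{k-1}$, and we use it to give $TZ_r$ a complex structure. On $TZ_r$,
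$$\omega_0=\frac i2\left(\sum_{j\geq2}e^j\wedge\bar e^j-\frac{\psi\wedge\bar\psi}{N(1-|t|^2)}\right).$$
This form has type $(1,1)$, and the associated quadratic form is
$$\sum_{j\geq2}|e^j|^2-\frac{|\psi|^2}{N(1-|t|^2)}=g_\sA-\frac{|\beta|^2}{N}-\frac{|\bar\beta+t\beta|^2}{N(1-|t|^2)}=\hat g.\qedhere$$
\end{proof}

The torus acts on $Z_r$ preserving this structure, and acts freely on the level set $M_r$ of the moment map. Hence $M_r$ is a regular level set, and $W_r$ is a closed symplectic manifold of real dimension $2(n+2r-1)$. The horizontal space of $M_r\to W_r$ is the orthogonal complement in $TZ_r$ of the complex span of the orbit directions, and so it is a complex subspace. Thus $W_r$ is almost K\"ahler for the metric $g_r$ that makes $(M_r,\hat g)\to (W_r,g_r)$ a Riemannian submersion. It remains to describe its topology.

\begin{prop}\label{topology}
For $r\geq2$ the manifold $W_r$ is connected and simply connected, and $b_k(W_r)=b_{k-2r}(Y)$ for all odd $k$.
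\end{prop}

\begin{proof}
The circle action $(z,w)\mapsto(\lambda z,\lambda^{-1}w)$ on $W_r$ is Hamiltonian. Its Hamiltonian is a multiple of
$$\nu=|z|^2-|w|^2=d-1+d|y|^2-|x|^2.$$
By \cite{Fr,Kirwan}, the Hamiltonian of a circle action on a closed symplectic manifold is a perfect Morse--Bott function with even indices, and its critical set is the fixed set. A point is fixed when the circle acts on its non-zero coordinates through a one-parameter subgroup of $\TT$. Comparing weights, this happens exactly when one of $x,z$ and one of $y,w$ vanish. There are four cases.
\begin{enumerate}
\item $y=z=0$. This is $\CC\PP^n\times\CC\PP^{r-1}$, where $\nu$ takes its minimum $-1$.
\item $z=w=0$. This is the zero set of $s$ in $\CC\PP^n$, which is diffeomorphic to $Y$. The normal directions are $z$ and $w$, and so the index is $2r$.
\item $x=y=0$. This is the flag manifold $\{\sum z_jw_j=0\}\subset\CC\PP^{r-1}\times\CC\PP^{r-1}$. The $x$-directions are tangent to $W_r$, and so the index is positive.
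\item $x=w=0$. This is $\CC\PP^{r-1}$, where $\nu$ takes its maximum $2d-1$.
\end{enumerate}
Only the second of these can have odd cohomology, which gives the formula for $b_k$. Now perturb $\nu$ to a Morse function, using on $\CC\PP^n\times\CC\PP^{r-1}$ a Morse function with even indices. The other critical manifolds have index at least two, so the result has one critical point of index zero and none of index one. Hence $W_r$ is connected and simply connected.
\end{proof}

\section{Ricci curvature and the Hessian of the moment map}\label{sec:ric}

In this section we prove Theorem \ref{thm:host}. We first show that the Ricci tensor of $W_r$ depends on $r$ in a very simple way, and then we estimate its leading term.

\subsection{Dependence on the dimension}
The group $U(r)$ acts on $\sA_r$ by $(z,w)\mapsto(Bz,\bar Bw)$ for $B\in U(r)$. This action commutes with $\TT$ and preserves $F$, $\mu$ and $\hat g$, as well as the almost K\"ahler structure of $Z_r$. For $k<r$, the submanifold $M_k\subset M_r$ is the fixed set of $U(r-k)$, and hence is totally geodesic. Geodesics of $W_r$ lift to horizontal geodesics of $M_r$, so $W_k\subset W_r$ is totally geodesic as well. It is an almost complex submanifold, and its induced structure is the one defined in section \ref{sec:red}. We identify tangent vectors of $W_r$ with their horizontal lifts.

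Write $\sA_5=\sA_4\times\CC^2$, with coordinates $(a,b)=(z_5,w_5)$ on the second factor. At a point of $M_4$, the standard real basis $e_1,\dots,e_4$ of $\CC^2$ is tangent to $M_5$ and horizontal, and it is an orthonormal basis of the normal space of $W_4$ in $W_5$. For $v\in TW_4$ we define
$$Q(v,v)=\sum_{i=1}^4\langle R^{W_5}(v,e_i)e_i,v\rangle.$$

\begin{lem}\label{affine}
Let $r\geq6$. Every tangent vector of $W_r$ is carried by some element of $U(r)$ to a vector $v\in TW_4$, and for such a vector
$$\Ric_{W_r}(v,v)=\Ric_{W_4}(v,v)+(r-4)\,Q(v,v).$$
Moreover, the operator norm of $\nabla J$ on $W_r$ is bounded independently of $r$.
\end{lem}

\begin{proof}
Consider a horizontal vector $(\dot x,\dot y,\dot z,\dot w)$ at $(x,y,z,w)$. The four vectors $z$, $\bar w$, $\dot z$, $\overline{\dot w}$ transform in the standard representation of $U(r)$, and so they can be moved simultaneously into $\CC^4$. The normal space of $W_4$ in $W_r$ is the orthogonal sum of the $r-4$ planes $\CC^2$ with coordinates $(z_j,w_j)$, $j>4$. Each of these planes is the normal space of $W_4$ in a totally geodesic copy of $W_5$, which gives the formula. In the same way, any two tangent vectors at a point can be moved into $TW_6$. Since $W_6$ is totally geodesic and almost complex, a bound for $\nabla J$ on $W_6$ is also a bound on $W_r$.
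\end{proof}

\subsection{The leading term}
Let $u\in M_4$. The gradients of $\mathrm{Re}\,F$, $\mathrm{Im}\,F$, $\mu_1$ and $\mu_2$ in $(U_4,\hat g)$ are independent at $u$. Hence there is a unique linear combination $f_u$ of these four functions, with constant coefficients, such that at the point $u$,
\begin{equation}\label{fu}
\langle\nabla f_u,\nabla\mathrm{Re}\,F\rangle=\langle\nabla f_u,\nabla\mathrm{Im}\,F\rangle=\langle\nabla f_u,\nabla\mu_1\rangle=0,\qquad\langle\nabla f_u,\nabla\mu_2\rangle=4.
\end{equation}
We also let $h'$ be the derivative of the expression \eqref{hdef} with respect to $N$, with $\beta$ and $p$ held fixed. Since $|t|<1/3$,
\begin{equation}\label{hprime}
|h'|\leq C\,\frac{\|\beta\|^2}{N^2}\,g_\sA.
\end{equation}

\begin{lem}\label{formula}
For a horizontal vector $v$ at $u\in M_4$,
$$Q(v,v)=\Hess f_u(v,v)-4h'(v,v),$$
where the Hessian is that of $(U_4,\hat g)$.
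\end{lem}

\begin{proof}
Put $\rho=|a|^2+|b|^2$. Passing from $\sA_4$ to $\sA_5$ leaves $\beta$ and $p$ unchanged and replaces $N$ by $N+\rho$. So on $U_4\times\CC^2$ the metric has the form
$$\hat g=\hat g_\rho+|da|^2+|db|^2,$$
where $\hat g_\rho$ is a family of metrics on $U_4$ with $\partial_\rho\hat g_\rho=h'$ at $\rho=0$. In particular, straight lines in the $\CC^2$ directions are geodesics. Each $U_4\times\RR e_i$ is totally geodesic, with metric $\hat g_{\ell^2}+d\ell^2$, where $\ell$ is the coordinate on $\RR e_i$. Therefore the curvature of $\hat g$ at $u$ satisfies
\begin{equation}\label{ambient}
\langle R(v,e_i)e_i,v\rangle=-\frac12\,\frac{d^2}{d\ell^2}\Big|_{\ell=0}\hat g_{\ell^2}(v,v)=-h'(v,v).
\end{equation}

Let $\II$ be the second fundamental form of $M_5$ in $(U_5,\hat g)$. The isometry $(a,b)\mapsto(-a,-b)$ commutes with $\TT$ and reverses $e_i$. It fixes $v$, the normal space of $M_5$ at $u$, and the vertical space at $u$. Hence $\II(v,e_i)=0$, and O'Neill's tensor of $M_5\to W_5$ vanishes on the pair $(v,e_i)$. By \eqref{ambient} and the formulas of Gauss and O'Neill,
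$$Q(v,v)=-4h'(v,v)+\langle\II(v,v),\mathbf H\rangle,\qquad \mathbf H=\sum_{i=1}^4\II(e_i,e_i).$$
If $f$ is a function that is constant on $M_5$, then $\langle\II(X,X),\nabla f\rangle=-\Hess f(X,X)$ for $X\in TM_5$. Thus $\langle\mathbf H,\nabla f\rangle=-\Delta f$, where $\Delta$ is the Euclidean Laplacian in $(a,b)$. The variables $a,b$ enter $F$, $\mu_1$ and $\mu_2$ through the terms $ab$, $|a|^2-|b|^2$ and $|b|^2$, whose Laplacians are $0$, $0$ and $4$. Comparing with \eqref{fu}, we find that $\mathbf H=-\nabla f_u$, and hence $\langle\II(v,v),\mathbf H\rangle=\Hess f_u(v,v)$. As $U_4$ is totally geodesic in $U_4\times\CC^2$, this Hessian can be computed in $U_4$.
\end{proof}

The following estimate is the heart of the proof. Put
$$\Lambda=\frac{d^2+d-1}{2d-1},\qquad\text{so that}\qquad 1\leq\Lambda<\frac{d+2}2.$$

\begin{prop}\label{estimate}
If $\kappa$ is small enough, then on $W_4$,
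$$\Big(\frac2d-C\delta\Big)g_4\leq Q\leq(2\Lambda+C\delta)\,g_4.$$
\end{prop}

\begin{proof}
We prove these bounds for the quadratic form $\Hess f_u-4h'$ on the whole of $T_u\sA_4$, with $\hat g$ in place of $g_4$. By Lemma \ref{formula} this is enough.

Suppose first that $u$ lies in the open region where $|x|>1/2$ or $|x|<1/4$. For $\eta=(\eta_1,\eta_2)\in\RR^2$, let $E_\eta$ be the vector field on $\sA_4$ that dilates the four factors at the rates $\langle\eta,\chi_x\rangle,\dots,\langle\eta,\chi_w\rangle$. In this region $\sigma$ is either $\kappa s$ or zero, and so
$$dF(E_\eta)=\eta_2F,\qquad \beta(E_\eta)=0.$$
The second equation gives $h(E_\eta,\cdot)=0$. Together with \eqref{cap}, it shows that throughout the region the $\hat g$-gradient of $\langle\eta,\mu\rangle$ is $2E_\eta$. The first equation shows that this gradient is orthogonal to $\nabla\mathrm{Re}\,F$ and $\nabla\mathrm{Im}\,F$ at $u$. Furthermore $d\mu(2E_\eta)=4G\eta$, where
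$$G=|x|^2\chi_x\chi_x^T+|y|^2\chi_y\chi_y^T+|z|^2\chi_z\chi_z^T+|w|^2\chi_w\chi_w^T.$$
If we now take $\eta=G(u)^{-1}(0,1)$, then $\langle\eta,\mu\rangle$ satisfies \eqref{fu}. Consequently
\begin{equation}\label{hess}
f_u=\langle\eta,\mu\rangle,\qquad \Hess f_u=\sL_{E_\eta}\hat g=\sL_{E_\eta}g_\sA+\sL_{E_\eta}h.
\end{equation}

Using \eqref{level}, we compute
$$G(u)=\begin{pmatrix}D+\theta^2&-\theta\\-\theta&1\end{pmatrix},\qquad D=d-1+\theta+(\theta-1)(d-\theta)=d\theta-(\theta-1)^2.$$
Hence $\eta=(\theta,D+\theta^2)/D$, and the four rates of dilation are
$$c_x=c_z=\frac\theta D,\qquad c_y=\frac{2\theta-1}D,\qquad c_w=\frac{(d+1)\theta-1}{D}.$$
We have $d-1+\theta\leq D\leq d\theta$ and $1\leq\theta\leq d$. It follows that
$$\frac1d\leq c_x\leq c_y\leq c_w\leq\frac{(d+1)\theta-1}{d-1+\theta}\leq\Lambda,$$
where the last step holds because the fraction is increasing in $\theta$. Since
$$\sL_{E_\eta}g_\sA=c_x\,\sL_Eg_V+2c_y|dy|^2+2c_z|dz|^2+2c_w|dw|^2,$$
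we obtain from \eqref{cap} that
\begin{equation}\label{mainterm}
\Big(\frac2d-C\delta\Big)g_\sA\leq\sL_{E_\eta}g_\sA\leq(2\Lambda+C\delta)\,g_\sA.
\end{equation}

We next bound $\sL_{E_\eta}h$. It vanishes where $|x|<1/4$. Where $|x|>1/2$, the flow of $E_\eta$ preserves the almost complex structure of $\sA_4$ and dilates $F$, hence also $\alpha$ and $\beta$, at the rate $\eta_2=c_z+c_w$. It dilates the four factors of $g_\sA$ at the rates $2c_x,\dots,2c_w$. Now $N$ is a sum of four non-negative terms, one for each factor, and $p$ comes from the first factor alone. So each of these five functions is an eigenfunction of $E_\eta$, with eigenvalue at most $C$ in absolute value. Therefore
$$\sL_{E_\eta}\beta=\eta_2\beta,\qquad|E_\eta N|\leq CN,\qquad|E_\eta t|\leq C|t|,$$
and differentiating \eqref{hdef} gives $|\sL_{E_\eta}h|\leq C\|\beta\|^2N^{-1}g_\sA$. Combining this with \eqref{hbound}, \eqref{hprime} and Lemma \ref{small}, we see that at $u$,
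$$|h|\leq C\delta^2g_\sA,\qquad|\sL_{E_\eta}h|\leq C\delta^2g_\sA,\qquad|h'|\leq C\delta^2g_\sA.$$
The required bounds at $u$ now follow from \eqref{hess} and \eqref{mainterm}.

It remains to treat the points of $M_4$ in the compact set
$$K=\{\mu=(d-1,1),\ 1/4\leq|x|\leq1/2\},$$
on which $|z|\geq1$. For $\kappa=0$ we have $F=\sum z_jw_j$ and $h=0$. In that case $dF$ and $d\mu$ are independent along $K\cap\{F=0\}$, and the argument above applies at these points without change. As $\kappa\to0$, the function $F$, the metric $\hat g$ and the tensor $h'$ converge smoothly near $K$ to their values at $\kappa=0$. The form $\Hess f_u-4h'$ depends continuously on these data and on $u$. By compactness, the bounds hold on $M_4\cap K$ for small $\kappa$, with $C$ replaced by $C+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:host}]
Since $d\Lambda<d(d+2)/2$, we can choose $\delta$, depending only on $d$, so that $18d\,\delta^2<1$, $2/d-C\delta>0$ and
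$$\frac{2\Lambda+C\delta}{2/d-C\delta}<\frac{d(d+2)}2.$$
Fix $J$, $s$ and $\tau$ accordingly, and then fix $\kappa$ so that Lemma \ref{small} and Proposition \ref{estimate} hold. The compact Riemannian manifolds $W_4$ and $W_6$ are now fixed. Let $\lambda_r$ and $\lambda_r'$ be the smallest and largest eigenvalues of the Ricci tensor over all of $W_r$. By Lemma \ref{affine} and Proposition \ref{estimate}, $\lambda_r\to\infty$, and $\lambda_r'/\lambda_r<d(d+2)/2$ for large $r$. Multiply the metric and the symplectic form by $\lambda_r$. The Ricci tensor is unchanged, so it satisfies the stated inequalities, while the operator norm of $\nabla J$ is divided by $\sqrt{\lambda_r}$ and so tends to zero. The topological statements are Proposition \ref{topology}.
\end{proof}

\section{A symplectic octic with odd first Betti number}\label{sec:octic}

We now prove Theorem \ref{thm:main}, for which we need a hypersurface $Y$ with an odd Betti number in odd degree. The plan is as follows.
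\begin{enumerate}
\item Auroux observed that the four-torus contains disconnected symplectic curves dual to multiples of the symplectic class (see \cite{Gi}). We transplant his configuration to the Kummer surface, and from there to a quartic $X\subset\CC\PP^3$. This gives a disconnected symplectic curve $B\subset X$ in the class $8H$.
\item Imitating the classical degeneration of an octic to a double quartic, we embed the double cover of $X$ branched along $B$ as a symplectic hypersurface close to $X$.
\item The two sheets of the cover are joined only near the two components of $B$, and this creates exactly one class in first homology.
\end{enumerate}

\begin{lem}\label{curve}
There are a smooth quartic $X\subset\CC\PP^3$, disjoint connected $2$-dimensional subcomplexes $C_1,C_2\subset X$ which are integral cycles, with disjoint regular neighbourhoods $R_1,R_2$, and connected symplectic surfaces $B_i$ in the interior of $R_i$, with the following properties. The surface $B_i$ is homologous to $4C_i$ in $R_i$, and $B=B_1\sqcup B_2$ is Poincar\'e dual to $8H$.
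\end{lem}

\begin{proof}
Let $A=\RR^4/\ZZ^4$, with complex coordinates $\zeta_1=x_1+ix_3$ and $\zeta_2=x_2-ix_4$, and put
$$\varpi=\mathrm{Re}(d\zeta_1\wedge d\zeta_2)=dx_1\wedge dx_2+dx_3\wedge dx_4.$$
Let $S$ be the Kummer surface of $A$, and let $q:\tilde A\to S$ be the double cover by the blow-up of $A$ at its sixteen points of order at most two. The form $2\,d\zeta_1\wedge d\zeta_2$ descends to a nowhere vanishing holomorphic two-form on $S$. Its real part $\omega_S$ is symplectic, and $q^*\omega_S=2\varpi$. The class $[\omega_S]=q_*[\varpi]$ is integral and has square $4$. It is primitive, because the intersection form of $S$ is even. By Yau's theorem \cite{Yau} and hyperk\"ahler rotation, $\omega_S$ is a K\"ahler form for another complex structure on $S$, which makes $S$ a primitively polarized K3 surface of degree four. The moduli space of such surfaces is connected \cite[Chapter 6]{Hu}. By Moser's theorem, $(S,\omega_S)$ is therefore symplectomorphic to a smooth quartic $X$ with the form $\omega_{FS}/\pi$, which represents $H$. So it suffices to work in $S$.

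Consider the $\RR/\ZZ$-valued functions
$$\ell_1=x_1,\qquad\ell_2=x_2+x_4,\qquad\ell_3=x_2-x_4,\qquad\ell_4=x_3,$$
and the tori $T_{ij}(c)=\{\ell_i=\ell_j=c\}$ for $ij\in\{12,34,13,42\}$. We orient them to be dual to $\varphi_{ij}=d\ell_i\wedge d\ell_j$. With $\mathrm{vol}=dx_1\wedge dx_2\wedge dx_3\wedge dx_4$, one checks that
$$\varphi_{ij}\wedge\varpi=\mathrm{vol},\qquad\varphi_{12}\wedge\varphi_{34}=\varphi_{13}\wedge\varphi_{42}=2\,\mathrm{vol},\qquad\varphi_{12}+\varphi_{34}+\varphi_{13}+\varphi_{42}=2\varpi.$$
Thus the tori are symplectic, and $T_{12}$ meets $T_{34}$ transversely and positively, as does $T_{13}$ with $T_{42}$. If $2c\neq0$, then $T_{ij}(c)$ is disjoint from its image $T_{ij}(-c)$ under $-1$. It therefore projects to an embedded symplectic torus $\bar T_{ij}(c)\subset S$, whose dual class pulls back to $2[\varphi_{ij}]$. Set
$$C_1=\bar T_{12}(1/8)\cup\bar T_{34}(1/8),\qquad C_2=\bar T_{13}(1/4)\cup\bar T_{42}(1/4).$$
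Both sets are connected. They are disjoint, because each of the pairs $12,34$ shares an index with each of the pairs $13,42$, and $\pm1/8\neq\pm1/4$ in $\RR/\ZZ$. The class dual to $C_1+C_2$ pulls back to $4[\varpi]$, and so it equals $2[\omega_S]$. Choose disjoint regular neighbourhoods $R_i$ of $C_i$, and replace each torus by four nearby parallel copies, by varying $c$. The result has only positive transverse double points. The standard local smoothing of these points, as in \cite{Gi}, gives the surfaces $B_i$.
\end{proof}

Choose a smooth section $s_0$ of $\sO(8)|_X$ which vanishes transversely along $B$, inducing its symplectic orientation.

\begin{lem}\label{embed}
The double cover $\{\xi\in\sO(4)|_X\ :\ \xi^2=s_0\}$ of $X$ is diffeomorphic to a symplectic hypersurface $Y\subset\CC\PP^3$ of degree $8$.
\end{lem}

\begin{proof}
In this proof $c_0,c_1,\dots$ are positive constants independent of the small parameter $\kappa$. Let $f$ be the quartic polynomial defining $X$. On a tubular neighbourhood of $X$, identify $\sO(4)$ and $\sO(8)=\sO(4)^2$ with the pull-backs of their restrictions to $X$, by parallel transport along normal geodesics. Let $s$ be a smooth section of $\sO(8)$ on $\CC\PP^3$ that equals the pull-back of $s_0$ near $X$, and put
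$$P=f^2-\kappa^2s,\qquad Y=\{P=0\}.$$
On $Y$ we have $|f|^2=\kappa^2|s|$, so $|f|\leq c_0\kappa$, and $Y$ lies close to $X$. The section $f$ defines a fibre-preserving diffeomorphism from a neighbourhood of $X$ onto a neighbourhood of the zero section of $\sO(4)|_X$. It carries $Y$ to $\{\xi^2=\kappa^2s_0\}$, which is diffeomorphic to the given double cover.

To see that $Y$ is symplectic, choose an $\omega_{FS}$-compatible $J$ on $\CC\PP^3$ as follows. Along $X$ it preserves $TX$ and is standard on $TX^\perp$. Along $B$ it also preserves $TB$, and makes $\nabla s_0$ complex linear. The last condition can be met because every positively oriented complex structure on a symplectic plane is compatible. With respect to $J$, the form $\dbar f$ vanishes along $X=\{f=0\}$, and $\dbar s$ vanishes along $B=\{f=s=0\}$. Both sets are cut out transversely, and so
$$\|\dbar f\|\leq c_1|f|,\qquad\|\dbar s\|\leq c_1(|f|+|s|).$$
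It follows that on $Y$,
$$\|\dbar P\|\leq2c_1|f|^2+c_1\kappa^2(|f|+|s|)\leq c_2\kappa|f|.$$
At a point of $Y\setminus X$, let $v$ be the unit vector tangent to the normal geodesic through it. Then $\nabla_vs=0$ and $|\nabla_vf|\geq c_3$, so that $|\nabla_vP|\geq2c_3|f|$. For small $\kappa$ this gives $\|\partial P\|>\|\dbar P\|$. At a point of $Y\cap X=B$, the form $\nabla P=-\kappa^2\nabla s$ is complex linear and non-zero, and the same inequality holds. By Donaldson's criterion \cite{Do}, a section with $\|\partial P\|>\|\dbar P\|$ along its zero set vanishes transversely on a symplectic submanifold. With its symplectic orientation this submanifold is dual to the first Chern class, which here is $8H$.
\end{proof}

\begin{prop}\label{bone}
The hypersurface $Y$ of Lemma \ref{embed} has $b_1(Y)=1$.
\end{prop}

\begin{proof}
Let $X_0$ be the complement in $X$ of the interiors of $R_1$ and $R_2$. It is connected, since the $C_i$ have codimension two. As $X$ is simply connected, a loop in $X_0$ bounds a singular disc $\Sigma$ in $X$. In a trivialization of $\sO(4)$ over $\Sigma$, the winding number of $s_0$ along the loop is $\Sigma\cdot B=4\,\Sigma\cdot(C_1+C_2)$, which is even. Hence the cover $Y\to X$ is trivial over $X_0$. The preimage of each $R_i$ is connected, since $R_i$ is connected and contains branch points. Thus the connected manifold $Y$ is the union of two pieces, each with two components, whose intersection has at least four components. The Mayer--Vietoris sequence gives $b_1(Y)\geq 4-4+1=1$.

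For the reverse inequality, triangulate $X$ with $B$ as a subcomplex and lift the triangulation to $Y$. With coefficients in $\ZZ/2$ there is an exact sequence
$$0\to C_*(X,B)\to C_*(Y)\to C_*(X)\to0,$$
in which the first map sends a simplex outside $B$ to the sum of its two lifts. Since $H_1(X;\ZZ/2)=0$, the group $H_1(Y;\ZZ/2)$ is a quotient of $H_1(X,B;\ZZ/2)$. The latter is $\ZZ/2$, because $B$ has two components. Hence $b_1(Y)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:host} to $Y$, with $n=3$ and $d=8$, so that $d(d+2)/2=40$. For all large $r$ we obtain a manifold $W_r$ of real dimension $2(2r+2)$ with the required bounds, and $b_{2r+1}(W_r)=1$ by Proposition \ref{bone}. This settles all large even $m$. For odd $m$, take the product of $W_r$ with the unit round two-sphere. The bounds persist, and since $b_{2r-1}(W_r)=0$, the product also has $b_{2r+1}=1$. Finally, the odd-degree Betti numbers of a compact K\"ahler manifold are even.
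\end{proof}

\begin{appendix}
\section{Nearly holomorphic sections}

\setcounter{thm}{0}
\renewcommand{\thethm}{\Alph{section}\arabic{thm}}

This appendix proves the statement used at the start of section \ref{sec:red}. The argument is symplectic inflation along $Y$ (cf.\ \cite{LM}), carried out on a standard disc bundle as in \cite{Bi}, while keeping track of a connection. We give $\sO(d)$ its standard unitary connection $\nabla$, with curvature form $\Omega=iF_\nabla=2d\,\omega_{FS}$.

\begin{prop}\label{inflate}
Let $Y\subset\CC\PP^n$ be a symplectic hypersurface of degree $d$, and let $\delta>0$. There are an $\omega_{FS}$-compatible almost complex structure $J$ and a smooth section $s$ of $\sO(d)$, vanishing transversely along a submanifold diffeomorphic to $Y$, such that
$$\|\dbar_Js\|\leq\delta|s|$$
at every point, the norm being that of $\omega_{FS}(\cdot,J\cdot)$.
\end{prop}

\begin{proof}
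The normal bundle $\pi:\mathcal N\to Y$ has first Chern class $dH|_Y$, so it has a unitary connection with curvature form $\Omega_Y=\Omega|_Y$. Let $\vartheta$ be the angular form of this connection on $\mathcal N\setminus Y$, so that $d\vartheta=-\pi^*\Omega_Y$, and let $\rho=|v|^2/2$ for $v\in\mathcal N$. By the symplectic neighbourhood theorem, we may identify a neighbourhood of $Y$ with $\{\rho<3\rho_0\}$, for some small $\rho_0$, in such a way that
$$\Omega=d\rho\wedge\vartheta+(1-\rho)\,\pi^*\Omega_Y.$$
On $\{\rho\leq2\rho_0\}$ let $J$ be the complex structure of $\mathcal N$ on vertical vectors, and the lift of a compatible structure of $Y$ on horizontal vectors. Then $d\rho\circ J=-2\rho\,\vartheta$. Extend $J$ to a compatible structure on $\CC\PP^n$.

Choose a non-increasing smooth function $\phi(\rho)$ which equals $1$ near $0$ and vanishes for $\rho\geq\rho_0$. Define $k(\rho)$ by $2\rho k'=\phi$ and $k=0$ for $\rho\geq\rho_0$. Let $L$ be the Hermitian line bundle obtained by gluing $\pi^*\mathcal N$ to the trivial bundle on $\CC\PP^n\setminus Y$ by means of the unit section $\mathbf e=v/|v|$. Define a section and a unitary connection of $L$ by
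$$s=e^{k}\,\mathbf e,\qquad\nabla^0\mathbf e=i\phi\,\vartheta\otimes\mathbf e.$$
Near $Y$, the section $s$ is a constant multiple of the tautological section $v$, and $\nabla^0$ is pulled back from $\mathcal N$. So both are smooth, and $s$ vanishes transversely along $Y$. The form
$$\nabla^0s=k'\,(d\rho-i\,d\rho\circ J)\otimes s$$
is complex linear. The curvature form of $\nabla^0$ is
$$\Theta=-\phi'\,d\rho\wedge\vartheta+\phi\,\pi^*\Omega_Y,$$
which is $J$-invariant and non-negative.

Since $c_1(L)=dH$, we can identify $L$ with $\sO(d)$ as a Hermitian bundle, and write $\nabla=\nabla^0+i\gamma$ for a smooth real one-form $\gamma$. For $0<\tau\leq1$, the connection $\nabla^\tau=\nabla^0+i\tau\gamma$ has curvature form
$$\Omega_\tau=(1-\tau)\Theta+\tau\Omega.$$
This form is symplectic and compatible with $J$, and the metrics $g_\tau=\Omega_\tau(\cdot,J\cdot)$ satisfy $g_\tau\geq\tau g_1$. Therefore
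$$\|(\nabla^\tau s)^{0,1}\|_{g_\tau}=\tau\,\|\gamma^{0,1}\|_{g_\tau}|s|\leq\sqrt\tau\,\|\gamma^{0,1}\|_{g_1}|s|.$$
The forms $\Omega_\tau$ are cohomologous, so Moser's theorem gives a diffeomorphism $\Psi$ with $\Psi^*\Omega_\tau=\Omega$. As $\CC\PP^n$ is simply connected, $\Psi^*(L,\nabla^\tau)$ is isomorphic to $(\sO(d),\nabla)$ as a Hermitian bundle with connection. For small $\tau$, the pair $(\Psi^*J,\Psi^*s)$ has the required properties.
\end{proof}
\end{appendix}

\end{document}
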